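\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\ep}{\epsilon}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator*{\einf}{ess\,inf}

\begin{document}
\title{$A_1$ weights and quasiconformal Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that every $A_1$ weight on $\R^n$, $n\geq 2$, is the product of a quasiconformal Jacobian and a weight with an arbitrarily high power in $A_1$. It follows that every $A_1$ deformation of $\R^n$ has a bi-Lipschitz embedding in $\R^{n+1}$. The second factor cannot be taken bounded, and the dimension $n+1$ cannot be lowered. We also give an application to parameterizations of Ahlfors regular spaces.
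\end{abstract}

\section{Introduction}

An Ahlfors $2$-regular and linearly locally contractible metric surface has quasisymmetric charts. This is due to Bonk and Kleiner for spheres \cite{BK} and to Wildrick in the local setting \cite{W}. As in \cite[Section 2]{W}, such a chart can be corrected to a bi-Lipschitz one as soon as there is a quasiconformal mapping with a comparable Jacobian. Deciding which weights $w$ on $\R^n$ are comparable to the Jacobian $J_f$ of a quasiconformal mapping $f\colon\R^n\to\R^n$ is the quasiconformal Jacobian problem of David and Semmes \cite{DS}, \cite{BHS1}. Equivalently, one asks when $\R^n$ with the quasimetric
$$\delta_w(x,y)=\Big(\int_{B(x,|x-y|)}w\Big)^{1/n}$$
is bi-Lipschitz equivalent to Euclidean space.

Weights that shrink distances meet strong obstructions \cite{S2}, \cite{Laakso}. The weights that, up to a constant, only expand distances as the scale decreases are the $A_1$ weights. Semmes proved that for these $(\R^n,\delta_w)$ has a bi-Lipschitz embedding in some $\R^N$ \cite{S1}, and Heinonen and Semmes asked whether they are all comparable to Jacobians \cite[Question 2]{HS}. Bishop gave a planar counterexample, which he realized as a surface in $\R^3$ \cite{Bishop}. Kovalev recently found, for every $n\geq2$, a compact null set on which no quasiconformal Jacobian blows up \cite{Kov}. Since some $A_1$ weight blows up on any given compact null set, this gives counterexamples in all dimensions. The positive results we know of concern special weights, such as those defined by logarithmic or Riesz potentials \cite{BHS2}, \cite{KM}. See \cite{DPT} for a survey.

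In this paper we show that the failure for $A_1$ weights is only an endpoint phenomenon. Our main results are the following two theorems.

\begin{theorem}\label{main}
Let $w$ be an $A_1$ weight on $\R^n$, $n\geq2$, and let $1\le p<\infty$. Then there is a quasiconformal mapping $f\colon\R^n\to\R^n$ such that $(w/J_f)^p$ is an $A_1$ weight.
\end{theorem}

\begin{theorem}\label{embed}
Let $w$ be an $A_1$ weight on $\R^n$, $n\geq2$. Then $(\R^n,\delta_w)$ has a bi-Lipschitz embedding in $\R^{n+1}$. It may be chosen to be the restriction of a quasiconformal mapping of $\R^{n+1}$.
\end{theorem}

The mapping in Theorem \ref{main} is locally Lipschitz from $(\R^n,\delta_w)$ to $\R^n$, and its inverse is locally H\"older continuous with exponent as close to $1$ as we wish. By the examples of Bishop and Kovalev, $w/J_f$ cannot in general be made comparable to a constant, and $\R^{n+1}$ cannot be replaced by $\R^n$. Neither theorem extends to all strong $A_\infty$ weights, even if a small loss is allowed on both sides in Theorem \ref{main}; see \cite{S2} for $n=3$, and \cite{Laakso} for Theorem \ref{embed}. We do not obtain a characterization of the Jacobians themselves.

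The proof is quantitative; see Theorem \ref{quant}. It runs as follows. The superlevel sets of an $A_1$ weight are nested, and each has small density in the previous one. Nothing else is known about them, and they may have full dimension. The task is to enlarge such a set $E$ almost conformally. Kovalev's example shows that this cannot be done at every point of $E$, so we use a random construction that fails only on a very small part of $E$.

We first find Lipschitz vector fields of divergence one on $E$. Two averages of such fields, living at very different scales, have nearly the same derivative on $E$. From such a pair we build a field that is nearly an infinitesimal isometry of $E$, but that rotates $E$ by a definite amount. Moving along it stretches $E$ at second order, and many random steps produce an expansion with small fluctuations. A separate deterministic construction removes the remaining anisotropy. Carrying this out on all superlevel sets raises the integrability exponent of the weight by a definite amount, and we iterate. Once the exponent is large, corrugations in one extra dimension give Theorem \ref{embed}.

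Several ingredients are borrowed. The duality argument in Lemma \ref{uy} comes from Uy \cite{Uy} and Davie and {\O}ksendal \cite{DO}. The principle that small sets have a direction in which Lipschitz functions are flexible underlies \cite{ACP} and \cite{DR}; see \cite{DM} for prescribed divergence with respect to a singular measure. The oscillations are those of Nash and Kuiper \cite{Nash}, \cite{Kuiper}. Lemma \ref{algebra} is a variant of Iwaniec's observation that the linear dilatation is not rank-one convex \cite{Iw}. Proposition \ref{slow} is in the spirit of the snowflake embeddings of David and Toro \cite{DT}.

\section{Application to parameterizations of regular spaces}

Let $(X,d)$ be an Ahlfors $n$-regular metric space, $n\geq2$, and let $\phi\colon\R^n\to X$ be a quasisymmetric homeomorphism. By Gehring's theorem, in the form given in \cite{DS} and \cite{S1}, the pull-back of Hausdorff $n$-measure has a density $J_\phi\in A_\infty$, and $d(\phi(x),\phi(y))$ is comparable to $\delta_{J_\phi}(x,y)$. Write $\av{g}{B}$ for the average of $g$ over $B$. We say that $\phi$ is a parameterization of class $(p,s)$, where $p\geq1$ and $s>0$, if
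$$\sup_B\ \av{J_\phi^p}{B}^{1/p}\,\av{J_\phi^{-s}}{B}^{1/s}<\infty,$$
the supremum being over all balls. H\"older's inequality then shows that for $x,y$ in a ball $B$ of radius $r$,
\begin{equation}\label{holder}
\frac1C\Big(\frac{|x-y|}{r}\Big)^{1+1/s}\leq\frac{d(\phi(x),\phi(y))}{\diam\phi(B)}\leq C\Big(\frac{|x-y|}{r}\Big)^{1-1/p}.
\end{equation}
The $A_\infty$ condition says that every $\phi$ is of class $(1,s)$ for some $s>0$.

\begin{theorem}\label{param}
If $X$ has a parameterization of class $(1,s)$, then it has one of class $(p,s')$ for every $p<\infty$ and every $0<s'<s$.
\end{theorem}

Thus every Ahlfors $n$-regular space that is quasisymmetric to $\R^n$ has quasisymmetric parameterizations with any H\"older exponent less than $1$. Moreover, up to an arbitrarily small loss of exponents, the bi-Lipschitz parameterization problem is one-sided: it suffices to find parameterizations with $s$ arbitrarily large.

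\begin{proof}
Let $\phi$ be of class $(1,s)$, and put $J=J_\phi$, $a=1+s$ and $q=1+s'$. The hypothesis says that $J^{-s}\in A_a$, so the maximal operator $M$ is bounded on $L^a(J^{-s}dx)$. Let $M_J$ be the maximal operator of the doubling measure $J\,dx$. Since $q<a$, the sublinear operator
$$Tg=Mg+J\,\big(M_J(|g/J|^q)\big)^{1/q}$$
is bounded on the same space. Following Rubio de Francia \cite{RdF}, take a non-zero $g\geq0$ in this space and set $w=\sum_{j\geq0}(2\|T\|)^{-j}T^jg$. Then $Tw\leq Cw$. Hence $w\in A_1$, and $u=w/J$ satisfies $M_J(u^q)\leq Cu^q$.

Let $f$ and $v=w/J_f$ be given by Theorem \ref{quant}, and set $\psi=\phi\circ f^{-1}$. Then $J_\psi\circ f=v/u$. Fix a ball $B$, and let $\mu$ and $\nu$ be the essential infima of $v$ and $u$ on $B$. Since $v^p\circ f^{-1}\in A_1$, we have $\av{J_\psi^p}{f(B)}\leq C(\mu/\nu)^p$ and $\int_Bw\leq C\mu|f(B)|$. Furthermore,
$$\int_{f(B)}J_\psi^{-s'}=\int_B\frac{u^q}{v^q}J\leq C\frac{\nu^q}{\mu^q}\int_BJ\leq C\frac{\nu^{s'}}{\mu^q}\int_Bw\leq C\Big(\frac\nu\mu\Big)^{s'}|f(B)|.$$
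Every ball lies in a set $f(B)$ of comparable measure, so $\psi$ is of class $(p,s')$.
\end{proof}

\section{Notation, definitions and preliminary results}

Throughout, $n\geq2$. Unless we say otherwise, the constants $C$ and $c$, and those implicit in $O(\cdot)$, depend only on $n$ and on the order of any derivative involved. Balls are open, and $|E|$ is Lebesgue measure. For matrices, $\langle A,B\rangle=\tr A^TB$, the corresponding norm is $|A|$, and $\|A\|$ is the operator norm. We write $(a\otimes b)\xi=(b\cdot\xi)a$.

\subsection{Weights and quasiconformal mappings}

Let $M$ be the uncentered maximal operator. A weight $w>0$ is in $A_1$ if $Mw\leq[w]\,w$ almost everywhere for some least constant $[w]<\infty$. By the reverse H\"older inequality, $w^r\in A_1$ for some $r>1$, with $r$ and $[w^r]$ controlled by $n$ and $[w]$; see \cite[Chapter V]{Stein}.

We use the following standard facts \cite{V}, \cite{Gehring}. A $K$-quasiconformal mapping $f$ of $\R^n$ and its inverse are quasisymmetric and preserve null sets. Hence, quantitatively, $v^r\circ f^{-1}\in A_1$ if and only if there is a constant $C'$ such that
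\begin{equation}\label{ball}
\int_Bv^rJ_f\leq C'\big(\einf_Bv\big)^r|f(B)|\quad\text{for all balls }B.
\end{equation}
The $K$-quasiconformal mappings with $f(0)=0$ and $|f(e_1)|=1$ form a compact family, and the Jacobians of a convergent sequence converge weakly in $L^1$ on each ball. Finally, if $f\colon\Omega\to U$ is $K$-quasiconformal between proper open subsets of $\R^n$, then by \cite[Theorem 18.1]{V}
\begin{equation}\label{distortion}
f\big(B(x,c_K\dist(x,\partial\Omega))\big)\subseteq B\big(f(x),\tfrac12\dist(f(x),\partial U)\big).
\end{equation}

\subsection{Sparse sets}

For an open set $U\neq\R^n$, let $d_U(x)=\dist(x,\R^n\setminus U)$.

\begin{definition}
An open set $E\subseteq U$ is $\delta$-sparse in the open set $U$ if $|E\cap B|\leq\delta|B|$ for every ball $B$ that is not contained in $U$.
\end{definition}

\begin{lemma}\label{sparse}
The following statements hold.
\begin{itemize}
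\item[(i)] If $E$ is $\delta$-sparse in $U$, then $d_E\leq2\delta^{1/n}d_U$.
\item[(ii)] If $g\geq0$ is locally integrable and $0<s\le t$, then $\{Mg>t\}$ is $(Cs/t)$-sparse in $\{Mg>s\}$.
\item[(iii)] If $E$ is $\delta\delta'$-sparse in $U$ and $\delta,\delta'<1$, then there is an open set $V$ such that $E$ is $\delta'$-sparse in $V$ and $V$ is $C\delta$-sparse in $U$.
\item[(iv)] If $E$ is $\delta$-sparse in $U$ and $G\colon\R^n\to\R^n$ is $L$-bi-Lipschitz, then $G(E)$ is $L^{2n}\delta$-sparse in $G(U)$.
\end{itemize}
\end{lemma}

\begin{proof}
For (i), test with the ball $B(x,2d_U(x))$. For (ii), we may assume $t>3^ns$. Suppose $B$ contains a point where $Mg\leq s$. If a ball meets $B$ and is at least as large as $B$, then its triple contains $B$, so the average of $g$ on it is less than $t$. Thus $B\cap\{Mg>t\}\subseteq\{M(g1_{3B})>t\}$, and the weak type inequality applies. For (iii), take $V=\{M1_E>\delta'\}$ and use (ii), noting that $\{M1_E>\delta\delta'\}\subseteq U$. For (iv), enclose the preimage of a ball of radius $r$ in a ball of radius $Lr$.
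\end{proof}

\subsection{Whitney covers and regular matrix fields}

Let $U\neq\R^n$ be open and let $0<\ep\leq1/100$. There are balls $B_i=B(x_i,r_i)$ with $r_i=\ep d_U(x_i)$ such that the balls $\frac12B_i$ cover $U$, and each index has a color $c(i)\in\{1,\dots,m\}$ such that the balls $5B_i$ of any one color are disjoint. There are smooth functions $\chi_i\geq0$, compactly supported in $B_i$, with
$$\sum_i\chi_i^2=1\ \text{ on }U\quad\text{and}\quad|D^k\chi_i|\leq Cr_i^{-k}.$$
Here $m$ and $C$ do not depend on $\ep$. We call this an $\ep$-Whitney cover, and simply a Whitney cover when $\ep=1/100$.

A locally $L$-Lipschitz map on $U$ that is $O(d_U)$ extends by zero to an $L$-Lipschitz map on $\R^n$. If a vector field $v$ on $\R^n$ is $L$-Lipschitz with $L\leq1/2$, then $\id+v$ is a sense-preserving $(1+2L)$-bi-Lipschitz homeomorphism. All our bi-Lipschitz maps of $\R^n$ are compositions of such maps.

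For an invertible matrix $A$ and $s\in\R$, set
$$\Phi(A)=\log|A|+\log|A^{-1}|,\qquad\err(A,s)=\max\{\log\|A\|-s,\ \log\|A^{-1}\|+s\}.$$
Then $\Phi\geq\log n$ and $\err\geq0$. Moreover,
\begin{equation}\label{subadd}
\err(BA,s+t)\leq\err(B,s)+\err(A,t),\qquad\Phi(BA)\leq\Phi(A)+2\err(B,s).
\end{equation}

\begin{definition}
A $C^1$ field $A$ of invertible matrices is regular on $U$ if $|(\partial_\xi A)A^{-1}|\leq1/d_U$ on $U$ for all unit vectors $\xi$.
\end{definition}

A regular field is regular on every open subset. It satisfies $A(y)A(x)^{-1}=I+O(\ep)$ and $A(x)A(y)^{-1}=I+O(\ep)$ whenever $|x-y|\leq\ep d_U(x)$ and $\ep\leq1/2$.

\section{Factorization of $A_1$ weights}

We prove the following quantitative form of Theorem \ref{main}.

\begin{theorem}\label{quant}
Let $w$ be an $A_1$ weight on $\R^n$ and let $1\leq p<\infty$. There is a $K$-quasiconformal mapping $f\colon\R^n\to\R^n$ such that, with $v=w/J_f$, both $v^p$ and $v^p\circ f^{-1}$ are $A_1$ weights. Their $A_1$ constants and $K$ are bounded in terms of $n$, $p$ and $[w]$.
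\end{theorem}

\subsection{Prescribed divergence on a sparse set}

\begin{lemma}\label{uy}
Let $B$ be a ball of radius $r$, and let $E$ be an open set with $|E\cap B|\leq|B|/2$. Let $\varphi$ be smooth and supported in $B$, with $|D^k\varphi|\leq Cr^{-k}$ for $k\geq0$. Then there is a Lipschitz vector field $v$, supported in $4B$, such that $|Dv|\leq C$. It is smooth on $E$, and there
$$\dv v=\varphi\quad\text{and}\quad|D^{k+1}v|\leq C\min\{r,d_E\}^{-k}.$$
\end{lemma}

\begin{proof}
We may assume that $B$ is the unit ball. Put $F=B\setminus E$. The matrix-valued operator $T=D^2\Delta^{-1}$ and its adjoint are bounded on $L^2$ and of weak type $(1,1)$. Let $\sigma\in L^1\cap L^2$ be matrix-valued. At each point of $F$, one of $|T^*\sigma|$ and $|1-T^*\sigma|$ is at least $1/2$. Hence
$$|F|\leq C\big(\|1-T^*\sigma\|_{L^1(F)}+\|\sigma\|_{L^1(\R^n)}\big).$$
So $(1,0)$ has distance at least $c$ from the subspace of all pairs $(T^*\sigma|_F,\sigma)$ in $L^1(F)\oplus L^1(\R^n;\R^{n\times n})$. The Hahn--Banach theorem gives a function $b$ vanishing off $F$, and a matrix field $S$, both bounded by $C$, such that $\int b=1$ and $\int b\,T^*\sigma=\int\langle S,\sigma\rangle$ for all $\sigma$. Thus $Tb=S$ is bounded.

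Let $g=\varphi-(\int\varphi)b$ and $u=\nabla\Delta^{-1}g$. Then $|u|+|Du|\leq C$, $\dv u=g$, and $u$ is harmonic off $\overline B$. Let $\zeta$ be a cutoff function equal to $1$ on $2B$ and supported in $3B$. We have $\dv(\zeta u)=g+\nabla\zeta\cdot u$. The last term is smooth with controlled derivatives, and it has mean zero because $g$ does. It is therefore the divergence of a smooth field $u'$ with controlled derivatives and support in $4B$. Put $v=\zeta u-u'$. On $E$ we have $\dv v=g=\varphi$ and $\Delta(Du)=D^2\varphi$, so interior estimates give the remaining bounds.
\end{proof}

If $E$ is $\delta$-sparse in $U$, then the balls of an $\ep$-Whitney cover of $U$ satisfy $|E\cap B_i|\leq(2/\ep)^n\delta|B_i|$. Taking $\varphi=\chi_i^2$ and summing gives the following.

\begin{corollary}\label{div}
There is $\delta_0=\delta_0(n)>0$ such that if $E$ is $\delta_0$-sparse in $U$, then there is a $C$-Lipschitz vector field $v$ that vanishes off $U$, is smooth on $E$, and satisfies $\dv v=1$ and $|D^{k+1}v|\leq Cd_E^{-k}$ on $E$.
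\end{corollary}

\subsection{Random bendings}

The next lemma is the heart of the proof. It is essential that the Lipschitz constant does not depend on $\eta$, and that \eqref{flex} holds at every point of $E$. All random objects below take finitely many values.

\begin{lemma}\label{bend}
For each $\eta>0$ there are $\delta_\eta>0$ and $C_\eta$ with the following property. Let $E$ be $\delta_\eta$-sparse in $U$, and let $\chi\colon U\to[0,1]$ be smooth with $|D^k\chi|\leq d_U^{-k}$ for $k=1,2$. Then there is a random pair $(X,Y)$ of $C$-Lipschitz vector fields that vanish off $U$ and wherever $\chi=0$. They are smooth on $E$, with $|D^2X|+|D^2Y|\leq C_\eta/d_E$, and at each point of $E$
\begin{equation}\label{flex}
\Ex|DX+DX^T|\leq\eta,\qquad\big|\Ex\big(DX^TDX+DY+DY^T\big)-\chi^2I\big|\leq\eta.
\end{equation}
\end{lemma}

\begin{proof}
Let $\ep>0$ be small, let $\ell\geq\ep^{-2}$ be an integer, and put $J=2^\ell$. If $\delta_\eta$ is small enough, repeated use of Lemma \ref{sparse} gives open sets
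$$U=U_0\supseteq U_1\supseteq\dots\supseteq U_{3J}=E,$$
each $\delta_0$-sparse in the preceding one, with $d_{U_{j+1}}\leq\ep^2d_{U_j}$. For $0\leq j<J$, let $v^j$ be the field that Corollary \ref{div} associates with $U_{3j+1}\subseteq U_{3j}$.

Choose $k\in\{1,\dots,\ell\}$ uniformly, and then choose uniformly a dyadic interval of length $2^k$ in $\{0,\dots,J-1\}$. Let $u$ and $v$ be the averages of the fields $v^j$ over its first and second halves. For fixed $x\in E$, the dyadic averages of $j\mapsto Dv^j(x)$ form a martingale with $\ell$ steps, bounded by $C$. Its increments are the matrices $\pm\frac12(Du(x)-Dv(x))$. By orthogonality,
\begin{equation}\label{close}
\Ex|Du(x)-Dv(x)|^2\leq C/\ell\leq C\ep^2.
\end{equation}

Let $j$ be the last index of the first half, and put $W=U_{3j+2}$. On $W$ the field $u$ varies slowly and the field $v$ is small:
\begin{equation}\label{scales}
\tr Du=1,\qquad|D^{k+1}u|+|D^k\chi|\leq C(\ep^2/d_W)^k\ \ (k=0,1,2),\qquad|v|\leq C\ep^2d_W.
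\end{equation}
In particular $n^{-1/2}\leq|Du|\leq C$ on $W$. Set $\beta=\chi/|Du|$.

Take a Whitney cover of $W$. For each color choose, independently and uniformly, a vector $b\in\{e_1,\dots,e_n\}$ and a phase $\vartheta\in\{0,\pi/2,\pi,3\pi/2\}$. Define
$$a(x)=\sqrt{2n}\,\sum_i\chi_i(x)\,\ep r_i\sin\Big(\frac{b_{c(i)}\cdot x}{\ep r_i}+\vartheta_{c(i)}\Big).$$
Then $|D^ka|\leq C(\ep d_W)^{1-k}$ on $W$. Given the dyadic interval, $\nabla a$ has mean zero and covariance $I+O(\ep)$ at each point of $W$. Let $a_1,\dots,a_n$ be conditionally independent copies of $a$, and let $u_l$ and $v_l$ be the components of $u$ and $v$. On $W$ define
$$X=\beta\sum_{l=1}^n\big(a_l\nabla u_l-v_l\nabla a_l\big),\qquad Y=-\frac{n-2}{2}\,\beta^2\sum_{l=1}^nv_l\nabla u_l,$$
and extend both fields by zero. By \eqref{scales}, they are $O(\ep d_W)$, and
\begin{align*}
DX&=\beta\sum_l\big(\nabla u_l\otimes\nabla a_l-\nabla a_l\otimes\nabla v_l\big)+O(\ep),\\
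DY&=-\frac{n-2}{2}\,\beta^2\sum_l\nabla u_l\otimes\nabla v_l+O(\ep).
\end{align*}
Thus $X$ and $Y$ are $C$-Lipschitz. The bound on second derivatives follows from \eqref{scales} and the estimate $|D^2v|\leq C/d_E$ on $E$.

Put
$$\Omega=\beta\sum_l\big(\nabla u_l\otimes\nabla a_l-\nabla a_l\otimes\nabla u_l\big),\qquad S=\sum_l\nabla u_l\otimes\nabla u_l.$$
Up to errors $O(\ep+|Du-Dv|)$, we have $DX=\Omega$ and $DY+DY^T=-(n-2)\beta^2S$. The matrix $\Omega$ is antisymmetric. If $b$ is a random vector with $\Ex\,b\otimes b=I$, then
$$\Ex\big|(\nu\otimes b-b\otimes\nu)\xi\big|^2=|\nu|^2|\xi|^2+(n-2)(\nu\cdot\xi)^2.$$
So, given the dyadic interval, the expectation of $\Omega^T\Omega$ is
$$\beta^2|Du|^2I+(n-2)\beta^2S+O(\ep)=\chi^2I+(n-2)\beta^2S+O(\ep).$$
By \eqref{close}, both quantities in \eqref{flex} are $O(\ep)$. Take $\ep$ to be a small multiple of $\min\{\eta,1\}$.
\end{proof}

\subsection{Expansion of sparse sets}

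In this subsection, $\{B_i\}$ is a Whitney cover of $U$, $\mathcal I$ is an arbitrary set of indices, and
\begin{equation}\label{rho}
\rho=\sum_{i\in\mathcal I}\chi_i^2.
\end{equation}

\begin{proposition}\label{expand}
Let $0<\tau<1$, let $0<\kappa\leq\kappa_0(n,\tau)$, and let $N\geq N_0(n,\tau,\kappa)$. Suppose that $E$ is $e^{-N/10}$-sparse in $U$. Then there is an $e^{\tau N}$-bi-Lipschitz map $G\colon\R^n\to\R^n$ that is the identity off $U$ and is smooth on $E$, with $|D^2G|\leq e^{\tau N}/d_E$ there. The function $\Theta=\err(DG,\kappa N\rho)$ vanishes on $E\setminus\bigcup_{i\in\mathcal I}B_i$, and
\begin{equation}\label{moment}
\int_{E\cap B_j}\exp\Big(\frac{\Theta}{\tau\kappa}\Big)\leq e^N|B_j|\quad\text{for every }j.
\end{equation}
\end{proposition}

\begin{proof}
Recall that $m$ is the number of colors, and set
$$\theta=\kappa^{2/3},\qquad T=\lceil2\kappa^{-1/3}N\rceil,\qquad\lambda=\frac{m}{\tau\kappa}.$$
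Thus $T\theta^2/2=\kappa N+O(1)$. We choose $\kappa_0$ small, then $\eta$ small in terms of $\tau$ and $\kappa$, and then $N_0$ large.

Take $V$ such that $E$ is $e^{-N/20}$-sparse in $V$ and $V$ is $Ce^{-N/20}$-sparse in $U$. Let $H$ be any composition of at most $mT$ maps that are $(1+C\theta)$-bi-Lipschitz and equal to the identity off $U$. Then $H$ is $L$-bi-Lipschitz with $L=\exp(C\kappa^{1/3}N)$. Hence $H(E)$ is $e^{-N/40}$-sparse in $H(V)$, and $H(V)$ is $e^{-N/40}$-sparse in $U$. In particular, $d_{H(V)}\leq2e^{-N/(40n)}d_U$. Lemma \ref{bend} therefore applies to $H(E)\subseteq H(V)$ with $\chi=\chi_i$, for any $i$. We call the resulting random map
$$g=\id+\theta X+\theta^2Y$$
a step in $B_i$ after $H$. It is $(1+C\theta)$-bi-Lipschitz, it is the identity off the support of $\chi_i$, and
\begin{equation}\label{displace}
|g-\id|\leq Ce^{-N/(40n)}d_U.
\end{equation}

Fix a point of $H(E)$ and a unit vector $\xi$. Let $\Delta$ be one of the two quantities
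$$\log|Dg\,\xi|-\tfrac12\theta^2\chi_i^2,\qquad\log|(Dg)^{-T}\xi|+\tfrac12\theta^2\chi_i^2.$$
We always have $|\Delta|\leq C\theta$, and
$$Dg^TDg=I+\theta(DX+DX^T)+\theta^2(DX^TDX+DY+DY^T)+O(\theta^3).$$
Outside an event of probability at most $\eta/\theta^2$, we have $|DX+DX^T|\leq\theta^2$. There $\Delta=\theta^2Z+O(\theta^3)$, where
$$Z=\pm\tfrac12\,\xi\cdot(DX^TDX+DY+DY^T-\chi_i^2I)\xi$$
satisfies $|Z|\leq C$ and $|\Ex Z|\leq\eta$. As $\lambda\theta^2=m\kappa^{1/3}/\tau\leq1$, for small $\eta$ we obtain
\begin{equation}\label{onestep}
\Ex e^{\lambda\Delta}\leq1+\eta+C\lambda\theta^3+C(\lambda\theta^2)^2+\eta\theta^{-2}e^{C\lambda\theta}\leq1+C\tau^{-2}\kappa^{2/3}.
\end{equation}

We treat the colors one at a time. Let $H_0$ be the map constructed for the earlier colors, initially the identity. For each $i\in\mathcal I$ of the current color separately, perform $T$ successive steps in $B_i$ after $H_0$, and let $G_i$ be their composition. For $x\in E$, set
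$$\Theta_i(x)=\err\big(DG_i(H_0(x)),\ \kappa N\chi_i(x)^2\big).$$
By \eqref{displace}, a point $x$ moves by at most $CTe^{-N/(40n)}d_U(x)$ during the whole construction. So $\Theta_i$ vanishes off $2B_i$, and the sum of the $T$ values of $\frac12\theta^2\chi_i^2$ along the trajectory of $x$ is $\kappa N\chi_i(x)^2+O(1)$.

Apply \eqref{onestep} conditionally at each step, with $\xi$ the direction of the current image of a basis vector $e_l$ under the derivative or its inverse transpose. Since $\|A\|\leq\sqrt n\max_l|Ae_l|$, this gives
$$\Ex e^{\lambda\Theta_i(x)}\leq e^{C\lambda}\big(1+C\tau^{-2}\kappa^{2/3}\big)^T\leq\exp\big(C\lambda+C\tau^{-2}\kappa^{1/3}N\big)\leq e^{N/2}.$$
We may therefore fix an outcome for which
\begin{equation}\label{select}
\int_{E\cap2B_i}e^{\lambda\Theta_i}\leq e^{N/2}|2B_i|.
\end{equation}
The maps $G_i$ of the current color have disjoint supports. Performing their steps simultaneously gives $T$ maps that are $(1+C\theta)$-bi-Lipschitz. We compose these with $H_0$ and pass to the next color.

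Let $G$ be the final map. It is $L$-bi-Lipschitz, and $L\leq e^{\tau N}$. The chain rule gives $|D^2G|\leq CC_\eta TL^4/d_E\leq e^{\tau N}/d_E$ on $E$. Near a point of $E$ outside the balls $B_i$, $i\in\mathcal I$, we have $G=\id$ and $\rho=0$. Finally, \eqref{subadd} shows that $\Theta\leq\sum_i\Theta_i$, with at most $m$ non-zero terms at each point. Thus $\Theta/(\tau\kappa)\leq\lambda\max_i\Theta_i$. Each $B_j$ meets boundedly many balls $2B_i$, all of comparable size, so \eqref{select} implies \eqref{moment}.
\end{proof}

\subsection{Restoring bounded dilatation}

For an invertible matrix $A$, put
$$P_+=\frac{AA^T}{|A|^2},\qquad P_-=\frac{(AA^T)^{-1}}{|A^{-1}|^2},\qquad P=P_+-P_-.$$
The matrices $P_\pm$ are positive with trace one, and they change by $O(|Z|)$ when $A$ is replaced by $(I+Z)A$ with $Z$ small. We have
\begin{align*}
\Phi((I+Z)A)-\Phi(A)={}&\tfrac12\log\tr\big((I+Z)P_+(I+Z)^T\big)\\
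&+\tfrac12\log\tr\big((I+Z)^{-T}P_-(I+Z)^{-1}\big).
\end{align*}
Hence, uniformly in $A$,
\begin{equation}\label{taylor}
\Phi((I+Z)A)=\Phi(A)+\langle P,Z\rangle+Q(Z)+O(|Z|^3),
\end{equation}
where
$$Q(Z)=\tfrac12\tr(ZP_+Z^T)+\tfrac12\tr(Z^TP_-Z)+\tr(P_-Z^2)-(\tr P_+Z)^2-(\tr P_-Z)^2.$$

\begin{lemma}\label{algebra}
There is $\Phi_0=\Phi_0(n)\geq1+\log n$ such that if $\Phi(A)\geq\Phi_0-1$, then one of the following holds:
\begin{itemize}
\item[(I)] $P$ is invertible and $|P^{-1}|\leq C$;
\item[(II)] there are vectors $\alpha$ and $\beta$ with $|\alpha|\leq C$, $|\beta|=1$, $|P\beta|\geq c$, $\alpha\cdot P\beta=0$ and $Q(\alpha\otimes\beta)=-2$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $P_+P_-=e^{-2\Phi(A)}I$, for large $\Phi(A)$ the pair $(P_+,P_-)$ is close to the compact set of pairs of positive semidefinite matrices with trace one and product zero. Invertibility of $P$ is an open condition. So is the existence of $\alpha$ and $\beta$ with $P\beta\neq0$, $\alpha\cdot P\beta=0$ and $Q(\alpha\otimes\beta)<0$, since $\alpha$ can be adjusted. By compactness and scaling, it suffices to verify one of these two conditions when $P_+P_-=0$.

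Suppose that $P$ is then singular. There are orthonormal vectors $f_1,f_2,f_3$ with $P_+f_1=p_1f_1$ and $P_-f_3=p_3f_3$, where $0<p_1,p_3\leq1$, such that $P_+$ kills $f_2,f_3$ and $P_-$ kills $f_1,f_2$. Take
$$\alpha=\frac2{p_1}f_1+sf_2+\frac12f_3,\qquad\beta=\frac12f_1-sf_2+\frac2{p_3}f_3.$$
Then $\alpha\cdot P_\pm\beta=1$ and $P\beta\neq0$. Moreover,
$$Q(\alpha\otimes\beta)=\frac{p_1}8|\alpha|^2+\frac{p_3}8|\beta|^2+\alpha\cdot\beta-2.$$
The coefficient of $s^2$ is at most $-3/4$, so this is negative for large $s$.
\end{proof}

\begin{lemma}\label{step}
There are positive constants $c_1$, $C_1$ and $\delta_1$, depending only on $n$, with the following property. Let $A$ be regular on $U$, let $E$ be $\delta$-sparse in $U$ with $\delta\leq\delta_1$, and suppose that $\Phi(A)\leq a$ on $E$, where $a\geq\Phi_0$. Then there are an open set $V$ with $E\subseteq V\subseteq U$ and a $2$-bi-Lipschitz map $g$, smooth on $V$ and equal to the identity off $U$, such that
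\begin{itemize}
\item[(i)] $(Dg\,A)\circ g^{-1}$ is regular on $g(V)$, and $g(E)$ is $C_1\delta$-sparse in $g(V)$;
\item[(ii)] $\Phi(Dg\,A)\leq a-c_1$ on $E$;
\item[(iii)] $Dg=I$ at the points of $E$ where $\Phi(A)\leq a-2$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $t>0$ be small, and put $\ep=t^3$. Let $\delta'$ be small in terms of $t$. If $\delta_1$ is small enough, Lemma \ref{sparse} gives open sets $U\supseteq V_1\supseteq V\supseteq E$ such that $V_1$ is $\delta'$-sparse in $U$, $V$ is $\delta'$-sparse in $V_1$, and $E$ is $C(\delta')\delta$-sparse in $V$.

Take an $\ep$-Whitney cover of $U$. Call $i$ active if $\Phi(A(x_i))\geq a-1$, and assign to each active index a type, (I) or (II), using Lemma \ref{algebra}. Let $P_i$ and $Q_i$ be the data of $A(x_i)$. On $5B_i$, the data $P$, $Q$ and $\Phi$ of $A$ differ from their values at $x_i$ by $O(\ep)$.

For $i$ of type (I), Lemma \ref{uy} gives a field $v_i$ with $\dv v_i=\chi_i^2$ on $V_1$. The field $y_i=-P_i^{-1}v_i$ is $C$-Lipschitz and satisfies $\langle P_i,Dy_i\rangle=-\chi_i^2$ on $V_1$.

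For $i$ of type (II), let $\alpha_i$ and $\beta_i$ be the associated vectors, and put $k_i=\ep^{-c(i)}\beta_i/r_i$. Summing over these indices, set
$$X=\sum_i\chi_i\alpha_i\frac{\sin(k_i\cdot x)}{|k_i|},\quad\text{so that}\quad DX=\sum_i\chi_i\cos(k_i\cdot x)\,\alpha_i\otimes\beta_i+O(\ep).$$
Then $\langle P,DX\rangle=O(\ep)$. Expand $Q(DX)$, freezing its coefficients at the centers of the balls. Up to $O(\ep)$, the result is $-\sum_i\chi_i^2$ plus a sum, with bounded overlap, of terms
$$q\,\chi_i\chi_j\cos(k\cdot x).$$
Here $q$ is a constant with $|q|\leq C$, the balls $B_i$ and $B_j$ meet, and either $i=j$ and $k=2k_i$, or $i\neq j$ and $k=k_i\pm k_j$. Distinct balls that meet have different colors. So $|k|\geq c/(\ep r_i)$, and $k/|k|$ is within $O(\ep)$ of one of $\pm\beta_i,\pm\beta_j$. It follows that $|P_ik|\geq c|k|$. The field
$$z=-q\,\chi_i\chi_j\frac{P_ik}{|P_ik|^2}\sin(k\cdot x)$$
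is therefore $C$-Lipschitz, and $\langle P,Dz\rangle$ cancels the given term up to $O(\ep)$.

Let $Y$ be the sum of all the fields $y_i$ and $z$, and put $g=\id+tX+t^2Y$. By \eqref{taylor},
$$\Phi(Dg\,A)=\Phi(A)-t^2\sum_{i\text{ active}}\chi_i^2+O(t^3)\quad\text{on }V_1.$$
The sum equals $1$ wherever $\Phi(A)\geq a-1/2$. For small $t$ this proves (ii) with $c_1=t^2/2$. A point where $\Phi(A)\leq a-2$ lies in no active ball $5B_i$, which proves (iii). On $V_1$ we have $|D^2g|\leq C(t)/d_{V_1}$, while $d_{g(V)}\circ g\leq4(\delta')^{1/n}d_{V_1}$. So (i) holds if $\delta'$ is small enough.
\end{proof}

\begin{proposition}\label{reset}
There is $C_2=C_2(n)$ with the following property. Let $A$ be regular on $U$, let $a\geq1$, let $E$ be $e^{-C_2a}$-sparse in $U$, and suppose that $\Phi(A)\leq a$ on $E$. Then there is an $e^{C_2a}$-bi-Lipschitz map $G$, smooth on $E$ and equal to the identity off $U$, such that $(DG\,A)\circ G^{-1}$ is regular on $G(E)$, and
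$$\Phi(DG\,A)\leq\Phi_0\quad\text{and}\quad\err(DG,0)\leq C_2\Phi(A)\quad\text{on }E.$$
\end{proposition}

\begin{proof}
Apply Lemma \ref{step} with the bounds $a,a-c_1,a-2c_1,\dots$ until the bound drops below $\Phi_0$. After each step, replace $U$, $E$ and $A$ by $g(V)$, $g(E)$ and $(Dg\,A)\circ g^{-1}$. There are at most $1+a/c_1$ steps, so the sparseness hypothesis persists if $C_2$ is large. By (iii), the derivative along the trajectory of $x\in E$ is the identity until the bound drops below $\Phi(A(x))+2$. At most $C\Phi(A(x))$ steps then remain, and each is $2$-bi-Lipschitz.
\end{proof}

\subsection{The proof of Theorem \ref{quant}}

We first combine the two constructions. Let $\{B_i\}$, $\mathcal I$ and $\rho$ be as in \eqref{rho}.

\begin{proposition}\label{generation}
Let $0<\tau\leq\tau_0(n)$, let $0<\kappa\leq\kappa_0(n,\tau)$, and let $N\geq N_1(n,\tau,\kappa)$. Let $A$ be regular on $U$ with $\Phi(A)\leq\Phi_0$, and let $E$ be $e^{-N/2}$-sparse in $U$. Then there is an $e^N$-bi-Lipschitz map $G$, smooth on $E$ and equal to the identity off $U$, such that
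\begin{itemize}
\item[(i)] $(DG\,A)\circ G^{-1}$ is regular on $G(E)$, and $\Phi(DG\,A)\leq\Phi_0$ on $E$;
\item[(ii)] $|\log J_G-n\kappa N\rho|\leq C_3(1+\Theta)$ on $E$, where $C_3=C_3(n)$, and $\Theta\geq0$ satisfies \eqref{moment} and vanishes off $\bigcup_{i\in\mathcal I}B_i$.
\end{itemize}
\end{proposition}

\begin{proof}
Choose open sets $U\supseteq E_1\supseteq E_2\supseteq E$, each $e^{-N/10}$-sparse in the preceding one. Let $G_1$ and $\Theta$ be given by Proposition \ref{expand} for $E_1$, and put $A_1=(DG_1\,A)\circ G_1^{-1}$. On $E_1$, for unit vectors $\xi$,
$$|(\partial_\xi A_1)A_1^{-1}|\circ G_1\leq\frac{Ce^{3\tau N}}{d_{E_1}},\qquad d_{G_1(E_2)}\circ G_1\leq2e^{\tau N-N/(10n)}d_{E_1}.$$
So $A_1$ is regular on $G_1(E_2)$ if $\tau_0$ is small. Also $\Phi(A_1)\leq\Phi_0+2\tau N$, and $G_1(E)$ is $e^{2n\tau N-N/10}$-sparse in $G_1(E_2)$. For small $\tau_0$, Proposition \ref{reset} applies to these data and gives a map $G_2$. The map $G=G_2\circ G_1$ is $e^N$-bi-Lipschitz and satisfies (i). By \eqref{subadd},
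$$\err(DG,\kappa N\rho)\leq\Theta+C_2(\Phi_0+2\Theta),$$
which implies (ii).
\end{proof}

The gain $\gamma$ in the next proposition does not depend on the $A_1$ constant. This is what allows us to iterate.

\begin{proposition}\label{gain}
Let $1<r_0\leq R$. There is $\gamma=\gamma(n,r_0,R)>0$ with the following property. Suppose that $r_0\leq r\leq R$, that $w^r\in A_1$, and that $w$ is bounded away from zero. Then there is a quasiconformal mapping $h$ of $\R^n$ such that $w'=(w/J_h)\circ h^{-1}$ is bounded away from zero and $(w')^{r+\gamma}\in A_1$. The dilatation of $h$ and $[(w')^{r+\gamma}]$ are bounded in terms of $n$, $r_0$, $R$ and $[w^r]$.
\end{proposition}

\begin{proof}
Put $\sigma=r_0-1$ and $C_4=(R+2)C_3$, and set
$$\tau=\min\Big\{\tau_0,\frac{\sigma}{4C_4}\Big\},\qquad\kappa=\min\Big\{\kappa_0(n,\tau),\frac1{nR}\Big\},\qquad\gamma=\sigma\kappa,\qquad r'=r+\gamma.$$
Let $N$ be large in terms of $n$, $r_0$ and $R$. In this proof $C$ may depend on $n$ and $R$, but not on $N$. The constants in $\lesssim$ and $\approx$ may also depend on $N$ and $[w^r]$.

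Let $\Omega_k=\{M(w^r)>e^{kN}\}$. After multiplying $w$ by a constant, we may assume that $\Omega_{-1}=\R^n\neq\Omega_0$. The set $\Omega_{k+1}$ is $Ce^{-N}$-sparse in $\Omega_k$, the intersection of all the $\Omega_k$ is null, and $w\approx e^{kN/r}$ almost everywhere on $\Omega_k\setminus\Omega_{k+1}$.

\bigskip\noindent\textit{Step 1: The construction.}
We construct bi-Lipschitz maps $h_k$ of $\R^n$, starting with $h_0=\id$. The map $h_k$ will be smooth on $\Omega_k$, and the field $A_k=Dh_k\circ h_k^{-1}$ will be regular on $U_k=h_k(\Omega_k)$, with $\Phi(A_k)\leq\Phi_0$. Suppose that $h_0,\dots,h_k$ are given.

Let $x\in\Omega_k$, $y=h_k(x)$, $d=d_{U_k}(y)$ and $s=|A_k(y)|$. On $B(y,d/2)$, all singular values of $A_k$ lie between $s/C$ and $Cs$. So the preimage of this ball contains $B(x,d/(Cs))$ and lies in $B(x,Cd/s)$. The dilatation of $h_k$ on $\Omega_k$ depends only on $n$, so \eqref{distortion} gives
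\begin{equation}\label{whitney}
C^{-1}d_{U_k}\circ h_k\leq|Dh_k|\,d_{\Omega_k}\leq Cd_{U_k}\circ h_k\quad\text{on }\Omega_k.
\end{equation}
Let $\{B_i\}$ be a Whitney cover of $U_k$, and call the sets $B_i^*=h_k^{-1}(B_i)$ the cells of generation $k$. They cover $\Omega_k$ with overlap at most $m$, and $\diam B_i^*\leq Cd_{\Omega_k}(z)$ for each $z\in B_i^*$. By \eqref{whitney}, the set $E=h_k(\Omega_{k+1})$ satisfies
\begin{equation}\label{density}
|E\cap B_i|\leq Ce^{-N}|B_i|.
\end{equation}
If a ball $B$ is not contained in $U_k$, then each $B_i$ that meets $B$ lies in $2B$. Hence $E$ is $e^{-N/2}$-sparse in $U_k$.

On $\Omega_k$, define
$$u_k=\frac{kN}r-\log J_{h_k},\qquad\bar u_k=\max_{0\leq j\leq k}u_j,\qquad D_k=\bar u_k-u_k,\qquad Z_k=e^{r'\bar u_k}J_{h_k}.$$
The function $D_k$ measures how far we have over-expanded. By regularity and \eqref{whitney}, $|\nabla u_j|\leq C/d_{\Omega_j}\leq C/d_{\Omega_k}$ for $j\leq k$. So $u_k$, $\bar u_k$ and $D_k$ oscillate by at most $C$ on each cell of generation $k$.

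Let $\mathcal I$ be the set of those $i$ for which $D_k<n\kappa N$ somewhere on $B_i^*$. Apply Proposition \ref{generation} to $U_k$, $E$, $A_k$ and $\mathcal I$, and set $h_{k+1}=G\circ h_k$. This continues the induction.

We have $h_{k+1}=h_k$ off $\Omega_k$. Lipschitz maps that agree on a set have the same derivative almost everywhere on it, so $\Phi(Dh_k)\leq\Phi_0+2N$ almost everywhere, for every $k$. The maps $h_k$ are thus uniformly quasiconformal, and the sequence is eventually constant at almost every point. It therefore converges to a quasiconformal mapping $h$, with $h=h_k$ off $\Omega_k$. Put $v=w/J_h$.

\bigskip\noindent\textit{Step 2: Estimates for one generation.}
Let $x\in\Omega_{k+1}$, and evaluate $J_G$, $\rho$ and $\Theta$ at $h_k(x)$. Then
$$D_{k+1}=\big(D_k-N/r+\log J_G\big)^+,\qquad\bar u_{k+1}-\bar u_k=\big(N/r-\log J_G-D_k\big)^+.$$
If $x\in B_i^*$ for some $i\in\mathcal I$, then $D_{k+1}\leq n\kappa N+C+nN$. Otherwise $\rho=\Theta=0$, so $\log J_G\leq C_3\leq N/r$ and $D_{k+1}\leq D_k$. Thus $D_k\lesssim1$ for all $k$. With the conventions $h_{-1}=\id$, $\bar u_{-1}=0$ and $Z_{-1}=1$, it follows that for $k\geq-1$,
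\begin{equation}\label{layers}
J_h\approx J_{h_k},\qquad v\approx e^{\bar u_k},\qquad v^{r'}J_h\approx Z_k\quad\text{a.e.\ on }\Omega_k\setminus\Omega_{k+1}.
\end{equation}
In particular, $v$ is bounded away from zero. Note also that $Z_{k+1}\lesssim Z_k$ on $\Omega_{k+1}$.

At each $x\in\Omega_{k+1}$, either $\rho=1$ or $D_k\geq n\kappa N$. Since $n\kappa\leq1/r$, this gives
$$\bar u_{k+1}-\bar u_k\leq N/r-n\kappa N+C_3(1+\Theta).$$
We also have $\log J_G\leq n\kappa N+C_3(1+\Theta)$. As $r'/r\leq1+\sigma\kappa$ and $(r'-1)n\geq2\sigma$, we obtain
$$\log(Z_{k+1}/Z_k)\leq(1-\sigma\kappa)N+C_4(1+\Theta).$$
H\"older's inequality with exponent $1/(C_4\tau\kappa)$, together with \eqref{moment} and \eqref{density}, shows that
$$\int_{E\cap B_i}e^{C_4\Theta}\leq Ce^{-N+2C_4\tau\kappa N}|B_i|\leq Ce^{-N+\sigma\kappa N/2}|B_i|.$$
The change of variables $y=h_k(x)$ turns $Z_k\,dx$ into $e^{r'\bar u_k}\,dy$, and $\bar u_k$ oscillates by at most $C$ on a cell. Hence, for large $N$, every cell $B^*$ of generation $k$ satisfies
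\begin{equation}\label{contract}
\int_{B^*\cap\Omega_{k+1}}Z_{k+1}\leq Ce^{-\sigma\kappa N/2}\int_{B^*}Z_k\leq\frac1{2m}\int_{B^*}Z_k.
\end{equation}

\bigskip\noindent\textit{Step 3: The $A_1$ condition.}
Let $B$ be a ball with center $x$ and radius $s$, and let $k\geq-1$ be the largest integer with $4B\subseteq\Omega_k$. The functions $\bar u_k$ and $\log J_{h_k}$ oscillate by at most $C$ on $2B$. Since $\bar u_j$ increases with $j$, \eqref{layers} gives $\einf_Bv\gtrsim e^{\bar u_k(x)}$. Since $4B\not\subseteq\Omega_{k+1}$, we have $|B\cap\Omega_{k+2}|\leq|B|/2$, and so $|h(B)|\gtrsim J_{h_k}(x)|B|$.

On $2B$ we have $d_{\Omega_{k+1}}\leq6s$. By Lemma \ref{sparse}(i), if $N$ is large then a cell of generation $j\geq k+2$ that meets $2B$ has diameter less than $2^{k+1-j}s$. Put $B^j=(1+2^{k+2-j})B$. A cell of generation $j$ that meets $B^{j+1}$ lies in $B^j$. Summing \eqref{contract} gives
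$$\int_{B^{j+1}\cap\Omega_{j+1}}Z_{j+1}\leq\frac12\int_{B^j\cap\Omega_j}Z_j,\qquad j\geq k+2.$$
As $B^{k+2}=2B$, we conclude that
$$\int_Bv^{r'}J_h\lesssim\sum_{j\geq k}\int_{B\cap\Omega_j}Z_j\lesssim Z_k(x)|B|\lesssim\big(\einf_Bv\big)^{r'}|h(B)|.$$
By \eqref{ball}, this completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{quant}]
Put $R=p+1$, and choose $1<r_0\leq R$ with $w^{r_0}\in A_1$. Suppose first that $w$ is bounded away from zero. After at most $1+R/\gamma$ applications of Proposition \ref{gain}, the exponent is at least $R$. Let $f$ be the composition of the mappings obtained. By the chain rule, the final weight is $(w/J_f)\circ f^{-1}$. So by \eqref{ball}, for each ball $B$ there is $\mu\geq0$ such that
\begin{equation}\label{final}
\mu J_f\leq w\ \text{ a.e.\ on }B\quad\text{and}\quad\int_Bw^RJ_f^{1-R}\leq C'\mu^R|f(B)|.
\end{equation}
Here $C'$ and the dilatation of $f$ depend only on $n$, $p$ and $[w]$.

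For general $w$, apply this to the weights $w+1/j$, whose $A_1$ constants are at most $[w]$. Normalize the resulting mappings $f_j$, and pass to a subsequence converging to a quasiconformal mapping $f$. For a fixed ball $B$, the numbers $\mu_j$ are bounded, since $\mu_j|f_j(B)|\leq\int_B(w+1)$. Let $\mu$ be a subsequential limit. The Jacobians converge weakly and $t\mapsto t^{1-R}$ is convex, so \eqref{final} holds for $w$ and $f$.

With $v=w/J_f$, \eqref{final} and \eqref{ball} show that $v^R\circ f^{-1}\in A_1$, and hence $v^p\circ f^{-1}\in A_1$. Moreover,
$$\big(\einf_Bw\big)\int_Bv^p\leq\int_Bw^RJ_f^{1-R}\leq C'\mu^p\int_Bw.$$
Thus $\av{v^p}{B}\leq C'[w]\mu^p\leq C'[w]\einf_Bv^p$, as desired.
\end{proof}

\subsection{The proof of Theorem \ref{embed}}

In codimension one, a corrugation stretches an open set at every point. Given $t>0$, call a smooth map $F\colon U\to\R^{n+1}$ \emph{$\lambda$-flat} if
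$$|\lambda^{-2}DF^TDF-I|\leq t^2/2\quad\text{and}\quad|D^2F|\leq\lambda/d_U.$$

\begin{lemma}\label{nash}
For each sufficiently small $t>0$ there is $\delta>0$ with the following property. If $F$ is $\lambda$-flat on $U$ and $E$ is $\delta$-sparse in $U$, then there is a $Ct\lambda$-Lipschitz map $\Psi\colon\R^n\to\R^{n+1}$, vanishing off $U$, such that $F+\Psi$ is $\lambda\sqrt{1+t^2}$-flat on $E$.
\end{lemma}

\begin{proof}
We may assume $\lambda=1$. Let $\nu$ be the oriented unit normal of $F$. Define $H$ by $DF^TDF+t^2H=(1+t^2)I$, so that $I/2\leq H\leq3I/2$. Take an $\ep$-Whitney cover of $U$ with $\ep=t^3$, and write
$$H(x_i)=\frac12\sum_{l=1}^n\alpha_{il}^2\,\beta_{il}\otimes\beta_{il}$$
with unit vectors $\beta_{il}$ and bounded scalars $\alpha_{il}$. Set
$$k_{il}=\frac{\ep^{-nc(i)-l}}{r_i}\beta_{il},\qquad\varphi_i=\chi_i\sum_l\alpha_{il}\frac{\sin(k_{il}\cdot x)}{|k_{il}|},\qquad\varphi=\sum_i\varphi_i.$$
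As in Lemma \ref{step}, up to $O(\ep)$ the matrix $\nabla\varphi\otimes\nabla\varphi$ is $\sum_i\chi_i^2H(x_i)$ plus a sum, with bounded overlap, of terms
$$q\,\chi_i\chi_j\cos(k\cdot x)\,(\beta\otimes\beta'+\beta'\otimes\beta).$$
Here $|q|\leq C$, $\beta$ and $\beta'$ are unit vectors, and $|k|\geq c/(\ep r_i)$. Letting $\beta'$ be the direction of the higher frequency and choosing the sign of $k$, we have $k/|k|=\beta'+O(\ep)$. The field $z=-q\,\chi_i\chi_j\,\beta\sin(k\cdot x)/|k|$ is $C$-Lipschitz, and $Dz+Dz^T$ cancels the given term up to $O(\ep)$.

Let $Z$ be the sum of the fields $z$. Put
$$\Psi=t\sum_i\varphi_i\,\nu(x_i)+t^2\sum_zDF(x_i)\,z,$$
where in the second sum $i$ is the first index belonging to $z$. Then
$$D(F+\Psi)=DF\,(I+t^2DZ)+t\,\nu\otimes\nabla\varphi+O(\ep).$$
Since $\nu$ is orthogonal to the range of $DF$, the induced metric is
$$DF^TDF+t^2\big(DZ+DZ^T+\nabla\varphi\otimes\nabla\varphi\big)+O(t^3)=(1+t^2)I+O(t^3).$$
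Finally, $|D^2(F+\Psi)|\leq C(t)/d_U\leq1/d_E$ on $E$ if $\delta$ is small.
\end{proof}

\begin{proposition}\label{slow}
For each $\ep>0$ there is $p=p(n,\ep)$ with the following property. If $v^p\in A_1$, then there is a bi-Lipschitz embedding $F\colon(\R^n,\delta_v)\to\R^{n+1}$ such that on each ball, of radius $s$ say, $F$ is within $\ep\lambda s$ of a similarity of some ratio $\lambda>0$.
\end{proposition}

\begin{proof}
Our constants will depend only on $n$, $\ep$ and $[v^p]$. By considering $v+1/j$ and using the Arzel\`a--Ascoli theorem, we may assume that $v$ is bounded away from zero.

Let $t$ be small, let $N$ be large in terms of $t$, and define $p\geq1$ by $e^{N/p}=(1+t^2)^{n/2}$. Put $U_k=\{M(v^p)>e^{kN}\}$, normalized so that $U_{-1}=\R^n\neq U_0$. For $k\geq0$, write $d_k=d_{U_k}$ and $\lambda_k=(1+t^2)^{k/2}$. Then Lemma \ref{nash} applies to $U_{k+1}\subseteq U_k$, and $d_{k+1}\leq td_k$.

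Starting from the inclusion $F_0$, we obtain maps $F_k$ that are $\lambda_k$-flat on $U_k$. The difference $F_{k+1}-F_k$ is $Ct\lambda_k$-Lipschitz and vanishes off $U_k$, so it is bounded by $Ct\lambda_kd_k$. Hence $F_k$ converges locally uniformly to a map $F$.

Set $d_{-1}=\infty$, $F_{-1}=F_0$ and $\lambda_{-1}=1$. Given $B=B(x,s)$, let $k\geq-1$ be the largest integer with $d_k(x)\geq s/t$. By flatness, $F_k$ is within $Ct\lambda_ks$ of a similarity of ratio $\lambda_k$ on $B$. The difference $F_{k+2}-F_k$ is $Ct\lambda_k$-Lipschitz. Since $d_{k+1}\leq2s/t$ on $B$, there we have
$$|F-F_{k+2}|\leq\sum_{j\geq k+2}Ct\lambda_j\,t^{j-k-2}s\leq Ct\lambda_ks.$$
So $F$ is within $Ct\lambda_ks$ of a similarity of ratio $\lambda_k$ on $B$. For small $t$, it follows that $|F(x)-F(y)|$ is comparable to $\lambda_ks$ when $|x-y|=s$. On the other hand, $B\subseteq U_k$ and $B(x,2s/t)\not\subseteq U_{k+1}$. Hence $\av{v}{B}$ is comparable to $e^{kN/p}$, and so to $\lambda_k^n$. Thus $|F(x)-F(y)|$ is comparable to $\delta_v(x,y)$.
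\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}]
Let $\ep$ be small, let $p$ be given by Proposition \ref{slow}, and let $f$ be given by Theorem \ref{quant}. The weight $V=(w/J_f)\circ f^{-1}$ satisfies $V^p\in A_1$, and $\int_{f(B)}V=\int_Bw$ for every ball $B$. Since $f$ is quasisymmetric and $V$ is doubling, $f$ is bi-Lipschitz from $(\R^n,\delta_w)$ to $(\R^n,\delta_V)$. If $F$ is the map that Proposition \ref{slow} associates with $V$, then $F\circ f$ is the desired embedding.

The last assertion follows from two theorems of Tukia and V\"ais\"al\"a. Every quasiconformal mapping of $\R^n$ extends to one of $\R^{n+1}$ \cite{TV1}. There is $s=s(n)>0$ such that a quasisymmetric embedding $\R^n\to\R^{n+1}$ also has such an extension, provided its distortion function satisfies $\eta(t)\leq t+s$ for $t\leq1/s$ \cite{TV2}. The approximation by similarities gives this condition for $F$ once $\ep\leq cs^3$.
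\end{proof}

\begin{thebibliography}{99}

\bibitem{ACP} G. Alberti, M. Cs\"ornyei and D. Preiss, Differentiability of Lipschitz functions, structure of null sets, and other problems, \emph{Proc. ICM 2010}, Vol. III, 1379--1394.

\bibitem{Bishop} C. J. Bishop, An $A_1$ weight not comparable with any quasiconformal Jacobian, \emph{Contemp. Math.} 432 (2007), 7--18.

\bibitem{BHS1} M. Bonk, J. Heinonen and E. Saksman, The quasiconformal Jacobian problem, \emph{Contemp. Math.} 355 (2004), 77--96.

\bibitem{BHS2} M. Bonk, J. Heinonen and E. Saksman, Logarithmic potentials, quasiconformal flows, and $Q$-curvature, \emph{Duke Math. J.} 142 (2008), 197--239.

\bibitem{BK} M. Bonk and B. Kleiner, Quasisymmetric parametrizations of two-dimensional metric spheres, \emph{Invent. Math.} 150 (2002), 127--183.

\bibitem{DS} G. David and S. Semmes, Strong $A_\infty$ weights, Sobolev inequalities and quasiconformal mappings, in \emph{Analysis and partial differential equations}, Dekker, 1990, 101--111.

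\bibitem{DT} G. David and T. Toro, Reifenberg flat metric spaces, snowballs, and embeddings, \emph{Math. Ann.} 315 (1999), 641--710.

\bibitem{DPT} G. C. David, P. Pankka and J. T. Tyson, The Heinonen--Semmes problems after thirty years, arXiv:2510.19179.

\bibitem{DO} A. M. Davie and B. {\O}ksendal, Analytic capacity and differentiability properties of finely harmonic functions, \emph{Acta Math.} 149 (1982), 127--152.

\bibitem{DM} L. De Masi and A. Marchese, Lipschitz solvability of prescribed Jacobian and divergence for singular measures, arXiv:2603.28912.

\bibitem{DR} G. De Philippis and F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016), 1017--1039.

\bibitem{Gehring} F. W. Gehring, The $L^p$-integrability of the partial derivatives of a quasiconformal mapping, \emph{Acta Math.} 130 (1973), 265--277.

\bibitem{HS} J. Heinonen and S. Semmes, Thirty-three yes or no questions about mappings, measures, and metrics, \emph{Conform. Geom. Dyn.} 1 (1997), 1--12.

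\bibitem{Iw} T. Iwaniec, The failure of lower semicontinuity for the linear dilatation, \emph{Bull. London Math. Soc.} 30 (1998), 55--61.

\bibitem{Kov} L. V. Kovalev, Quasiconformal Jacobians cannot blow up on every null set, arXiv:2612.42435.

\bibitem{KM} L. V. Kovalev and D. Maldonado, Mappings with convex potentials and the quasiconformal Jacobian problem, \emph{Illinois J. Math.} 49 (2005), 1039--1060.

\bibitem{Kuiper} N. H. Kuiper, On $C^1$-isometric imbeddings I, \emph{Indag. Math.} 17 (1955), 545--556.

\bibitem{Laakso} T. J. Laakso, Plane with $A_\infty$-weighted metric not bi-Lipschitz embeddable to $\R^N$, \emph{Bull. London Math. Soc.} 34 (2002), 667--676.

\bibitem{Nash} J. Nash, $C^1$ isometric imbeddings, \emph{Ann. of Math.} 60 (1954), 383--396.

\bibitem{RdF} J. L. Rubio de Francia, Factorization theory and $A_p$ weights, \emph{Amer. J. Math.} 106 (1984), 533--547.

\bibitem{S1} S. Semmes, Bi-Lipschitz mappings and strong $A_\infty$ weights, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 18 (1993), 211--248.

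\bibitem{S2} S. Semmes, On the nonexistence of bi-Lipschitz parameterizations and geometric problems about $A_\infty$-weights, \emph{Rev. Mat. Iberoamericana} 12 (1996), 337--410.

\bibitem{Stein} E. M. Stein, \emph{Harmonic analysis}, Princeton University Press, 1993.

\bibitem{TV1} P. Tukia and J. V\"ais\"al\"a, Quasiconformal extension from dimension $n$ to $n+1$, \emph{Ann. of Math.} 115 (1982), 331--348.

\bibitem{TV2} P. Tukia and J. V\"ais\"al\"a, Extension of embeddings close to isometries or similarities, \emph{Ann. Acad. Sci. Fenn. Ser. A I Math.} 9 (1984), 153--175.

\bibitem{Uy} N. X. Uy, Removable sets of analytic functions satisfying a Lipschitz condition, \emph{Ark. Mat.} 17 (1979), 19--27.

\bibitem{V} J. V\"ais\"al\"a, \emph{Lectures on $n$-dimensional quasiconformal mappings}, Lecture Notes in Math. 229, Springer, 1971.

\bibitem{W} K. Wildrick, Quasisymmetric structures on surfaces, \emph{Trans. Amer. Math. Soc.} 362 (2010), 623--659.

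\end{thebibliography}

\end{document}
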